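\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\A{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\cR{\mathcal{R}}
\let\eps\varepsilon
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PAut}{PAut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title{Cellular automata and Property A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the automorphism group of a nontrivial one-dimensional full shift does not have Property A. In particular, the symbol permutations and partial shifts of the full shift on six letters generate a residually finite group which is not exact.
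\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Property A was introduced by Yu \cite{Yu} as a weak, purely metric, form of amenability. For countable groups it is the same as exactness of the reduced C*-algebra, and it is difficult to find a group that lacks it: amenable, hyperbolic and linear groups all have it \cite{BO,GHW}.

Groups without Property A were constructed by Gromov \cite{Gromov,AD} and by Osajda \cite{Osajda}, who also found residually finite ones \cite{OsajdaRF}. These examples are made to order, by small cancellation over graphs of large girth. The problem that remains is to find such groups by other means, preferably among groups which are studied for their own sake. The expectation, recorded recently in \cite{BCGO}, has been that essentially all of the latter are exact.

The group that we consider is a classical one: the group $\Aut(\Sigma^\Z)$ of reversible one-dimensional cellular automata over a finite alphabet $\Sigma$. Its study goes back to Hedlund \cite{Hedlund} and to Boyle, Lind and Rudolph \cite{BLR}. It is countable and residually finite.

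Our main result (Theorem \ref{thm:main}) is that $\Aut(\Sigma^\Z)$ does not have Property A as soon as $|\Sigma|\geq2$. The same holds for the automorphism group of every uncountable sofic shift, and so of every infinite mixing shift of finite type.

Combined with a theorem of Salo \cite{SaloUniv}, this yields a finitely generated non-exact group with a very short description. Take a tape with two tracks, one binary and one ternary. Allow each track to be shifted on its own, and allow any permutation of the six symbols to be applied in all cells at once. These maps generate a non-exact group.

The proof uses no small cancellation. We write down a group $G$ of homeomorphisms of a Cantor set, most of whose generators are assigned one of three colours. If the Cantor set is coloured as well, and a generator may be used only when its colour is the one present at a marked point, then only amenable subgroups of $G$ arise. Property A turns this into almost invariant vectors with controlled supports. We rule these out by an inequality which passes from each scale of the Cantor set to the next, with summable losses.

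Several ingredients have well-known ancestors. Studying almost invariant vectors through their spectral measures on an abelian subgroup is the method of Burger \cite{Burger} and Shalom \cite{Shalom} for relative property (T). Passing from scale to scale is familiar from amenability proofs for self-similar groups \cite{BV}, and groups with finitely many singular points relative to an amenable group are treated in \cite{JNS}. Running a reversible Turing machine in separate zones of a tape is a standard way of producing cellular automata; see for instance \cite{KO,CS}.

Our argument allows for a locally finite kernel, which is harmless for Property A but not obviously so for coarse embeddings. It therefore leaves a question open: does every finitely generated subgroup of $\Aut(\Sigma^\Z)$ embed coarsely into a Hilbert space?

\medskip

Section \ref{sec:prelim} collects the background, and Section \ref{sec:criterion} isolates the consequence of Property A that we shall contradict. We define $G$ in Section \ref{sec:group}, and lift it to a group of cellular automata in Section \ref{sec:ca}. Section \ref{sec:freq} proves an inequality on a finite-dimensional torus, from which we deduce the main result in Section \ref{sec:vectors}.

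\section{Preliminaries}\label{sec:prelim}

\subsection{Shifts}

A \emph{subshift} is a closed shift-invariant subset $Y\subset\Sigma^\Z$, and $\Aut(Y)$ is the group of homeomorphisms of $Y$ commuting with the shift. A subshift is \emph{sofic} if it is a factor of a shift of finite type. We write $\PAut[2;3]$ for the group generated by the partial shifts and the symbol permutations of $(\{0,1\}\times\{0,1,2\})^\Z$. We shall use two embedding theorems, valid for every finite alphabet $\Sigma$:
\begin{itemize}
\item[(E1)] $\Aut(\Sigma^\Z)$ embeds in $\Aut(Y)$ for every uncountable sofic shift $Y$ (Salo \cite{SaloNote}, extending Kim and Roush \cite{KR}).
\item[(E2)] Every finitely generated subgroup of $\Aut(\Sigma^\Z)$ embeds in $\PAut[2;3]$ (Salo \cite{SaloUniv}).
\end{itemize}

\subsection{Property A}

A countable group $\Gamma$ has \emph{Property A} if for every finite $S\subset\Gamma$ and $\eps>0$ there are a finite set $F\subset\Gamma$ and probability measures $\mu_g$ on $F$, one for each $g\in\Gamma$, such that
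$$
\|s\mu_g-\mu_{sg}\|_1\leq\eps\qquad(s\in S,\ g\in\Gamma).
$$
It passes to subgroups, and is equivalent to exactness; see \cite[Section 5.1]{BO}.

We also note that a finitely generated group acting faithfully with orbits of bounded size is finite, since it has only finitely many subgroups of each finite index.

\subsection{Functions of unitaries}

Let $\T=\R/\Z$, and let $|x|$ be the distance from $x\in\T$ to $0$. We refer to the spectral variable $\theta\in\T$ of a unitary $U=e^{2\pi i\theta}$ as its \emph{frequency}, and for a bounded Borel function $\varphi$ on $\T$ we write $\varphi(U)$ for $\varphi(\theta)$. Similarly, given finitely many commuting unitaries with frequencies $u=(u_e)$, we regard bounded Borel functions of $u$ as operators.

\section{A criterion}\label{sec:criterion}

The following is a form of the averaging argument used for box spaces \cite[Section 11.5]{Roe} and for graphs of large girth \cite{Willett}.

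Let $G$ be a group generated by a finite set $\cS$ of involutions. An \emph{$\cS$-graph} is a finite set $\Omega$ together with, for each $s\in\cS$, a subset $\Omega_s\subset\Omega$ and an involution $\omega\mapsto s\omega$ of $\Omega_s$. A path which applies $s_1,\dots,s_l$ in turn has the \emph{label} $s_l\cdots s_1\in G$. The labels of closed paths at $\omega$ form a subgroup of $G$, the \emph{monodromy group} at $\omega$.

\begin{proposition}\label{prop:criterion}
Suppose that $G$ is the quotient of a countable group $\Gamma$ with Property A by an amenable normal subgroup. Then for every $\eps>0$ there is a finite set $F\subset G$ with the following property. For every $\cS$-graph $\Omega$ with amenable monodromy groups, there are unit vectors $\xi(\omega)\in\ell^2(G)$, $\omega\in\Omega$, supported in $F$, such that
$$
\|s\xi(\omega)-\xi(s\omega)\|\leq\eps\qquad(s\in\cS,\ \omega\in\Omega_s).
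$$
\end{proposition}

\begin{proof}
Lift each $s\in\cS$ to $\tilde s\in\Gamma$, and take measures $\mu_g$ as in the definition of Property A, for these lifts and for $\eps^2$. Let $F\subset G$ be the image of the finite set carrying them.

We may assume that $\Omega$ is connected; fix $\omega_0\in\Omega$. Let $\Gamma_\omega\subset\Gamma$ be the preimage of the set of labels of paths from $\omega_0$ to $\omega$. Then $\Gamma_{\omega_0}$ is an amenable group, and each $\Gamma_\omega$ is a left coset of it. Translating a left-invariant mean on $\Gamma_{\omega_0}$, we get means $m_\omega$ on $\Gamma_\omega$ with $\tilde sm_\omega=m_{s\omega}$ for $\omega\in\Omega_s$. Let $\nu_\omega$ be the image in $G$ of $\int\mu_g\,dm_\omega(g)$. This is a probability measure on $F$, and $\|s\nu_\omega-\nu_{s\omega}\|_1\leq\eps^2$. Put $\xi(\omega)=\nu_\omega^{1/2}$.
\end{proof}

\section{The group}\label{sec:group}

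Fix an integer $k>10^{17}$ with $k\equiv3\pmod4$. Let $K=\{0,\dots,k-1\}$ and $D=\{0,1,2\}$, and fix $P\subset K\setminus\{0\}$ of size $(k-1)/2$. Note that both $k$ and $|P|$ are odd.

Let $X=(K\times D)^\N$. We write its points as $\tau_0d_0\tau_1d_1\cdots$, and call the $\tau_i\in K$ \emph{types} and the $d_i\in D$ \emph{digits}. An \emph{$n$-cylinder} is obtained by prescribing $\tau_0d_0\cdots\tau_{n-1}d_{n-1}$; we identify it with $X$ by deleting this prefix. Let $C_n$ be the $n$-cylinder whose prefix consists of zeros. For $g\in\Homeo(X)$, let $g_n$ act as $g$ on $C_n$ and trivially elsewhere.

Let $\alpha\in\Homeo(X)$ find the first digit different from $0$ and apply the swap $1\leftrightarrow2$ to it. Let $\beta$ find the first digit different from $2$ and apply the swap $0\leftrightarrow1$. (If there is no such digit, the point is fixed.) This is a standard self-similar action of the infinite dihedral group, cf.\ \cite{Nek}. Let $\alpha',\beta'$ act as $\alpha,\beta$ when $\tau_0\in P$, and trivially otherwise. Put
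$$
t=\alpha\beta,\qquad p=\alpha'\beta'.
$$

\begin{lemma}\label{lem:t}
The map $t$ acts on $d_0$ by the cycle $0\to2\to1\to0$, and $t^3$ acts on a $1$-cylinder with digit $d$ as $t^{(-1)^d}$. Consequently $t$ permutes the $3^n$ strings $d_0\cdots d_{n-1}$ in a single cycle.
\end{lemma}

\begin{proof}
In the steps $0\to2$, $2\to1$ and $1\to0$, the later digits are acted on by $1$, $\beta$ and $\alpha$ respectively. Going once around gives $\alpha\beta$ if we start at $0$ or $2$, and $\beta\alpha$ if we start at $1$. The last statement follows by induction.
\end{proof}

Let $M=K\times\{1,2\}\times K$. We let $\rho\in\Sym(M)$ act on $X$ through the coordinates $(\tau_0,d_0,\tau_1)$, trivially when $d_0=0$. Thus $\rho_j$ is supported in $C_j\setminus C_{j+1}$, and infinite products of such maps over distinct $j$ are homeomorphisms. Let $\kappa\in\Sym(M)$ be the involution exchanging $(1,1,\tau')$ and $(1,2,\tau')$ for all $\tau'\in K$. Let $\cR$ consist of $\kappa$ and of all transpositions of two elements of $M$ with the same digit. Conjugating the transposition of $(1,1,0)$ and $(0,1,0)$ by $\kappa$, we see that $\cR$ generates $\Sym(M)$.

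\begin{definition}
The \emph{gates} are the following involutions of $X$:
\begin{itemize}
\item $\rho_0\rho_2\rho_4\cdots$ for $\rho\in\cR\setminus\{\kappa\}$, of \emph{colour} $0$;
\item $\rho_1\rho_3\rho_5\cdots$ for $\rho\in\cR\setminus\{\kappa\}$, of \emph{colour} $1$;
\item $\hat\kappa=\kappa_0\kappa_1\kappa_2\cdots$, of \emph{colour} $2$.
\end{itemize}
Let $\cS$ consist of $\alpha,\beta,\alpha',\beta'$ and the gates, and let $G=\langle\cS\rangle$.
\end{definition}

Denote by $\A_n$ the group of homeomorphisms which permute the $n$-cylinders and map each of them to its image by an element of $\langle\alpha,\beta\rangle$. It is virtually abelian. We have $\alpha,\beta,\alpha',\beta'\in\A_1$, and hence $\A_n\subset\A_{n+1}$. Also $\rho_j\in\A_{j+2}$ for all $\rho\in\Sym(M)$, while $\kappa_j\in\A_{j+1}$.

\begin{lemma}\label{lem:onecolour}
For every $n$ and every colour $i$, the group $G_{n,i}$ generated by $\A_n$ and the gates of colour $i$ is amenable.
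\end{lemma}

\begin{proof}
Increasing $n$, we may assume that $n\equiv i\pmod 2$. Then each gate of colour $i$ is the product of an element of $\A_n$ and of $b_n$, where $b$ is a gate of colour $0$ if $i\neq2$, and $b=\hat\kappa$ if $i=2$. So $G_{n,i}$ lies in the wreath product of a group $\Lambda$ with a finite symmetric group, where $\Lambda$ is generated by $\alpha$, $\beta$ and either the gates of colour $0$, or $\hat\kappa$. As $\langle\alpha,\beta\rangle$ is amenable, it suffices to show in each case that finitely many $\langle\alpha,\beta\rangle$-conjugates of these gates generate an amenable group.

A conjugate of a gate of colour $0$ fixes all the digits. It changes at most two types, whose positions are determined by the digits. So $l$ such conjugates generate a group with orbits of size at most $k^{2l}$, which is finite.

For the other case, let $X_j$ be the set of points whose types begin with $0^j1$. On $X_j$, the gate $\hat\kappa$ exchanges the digit prefixes $0^j1$ and $0^j2$, and it is trivial outside of these sets. In particular it commutes with $\alpha$, so we need only consider the involutions $t^{-s}\hat\kappa t^s$ with $|s|\leq l$. They preserve each $X_j$. Choose $J$ with $3^J>2l$. On $\bigcup_{j\geq J}X_j$ they have disjoint supports by Lemma \ref{lem:t}, and on $\bigcup_{j<J}X_j$ they agree with elements of $\A_J$. Hence they generate a virtually abelian group.
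\end{proof}

For $n\geq1$, let $\Omega^n$ be the set of colourings $\omega:X\to\{0,1,2\}$ which are constant on $n$-cylinders, and write $g\omega=\omega\circ g^{-1}$. We make $\Omega^n$ into an $\cS$-graph. The generators $\alpha,\beta,\alpha',\beta'$ are defined everywhere. A gate $b$ of colour $i$ is defined on
$$
\Omega^n_b=\{\omega\in\Omega^n\mid\omega\equiv i\text{ on }C_{n-1}\}.
$$
It does preserve this set, because it preserves $C_{n-1}$ and agrees with an element of $\A_n$ outside of $C_{n-1}$.

\begin{proposition}\label{prop:monodromy}
The monodromy groups of $\Omega^n$ are amenable.
\end{proposition}

\begin{proof}
Follow the points of colour $i$ along a path. When a gate of another colour is applied, none of these points lies in $C_{n-1}$, so they are moved by an element of $\A_n$. Hence the label of any path from $\omega$ agrees on $\omega^{-1}(i)$ with an element of $G_{n,i}$. The monodromy group at $\omega$ preserves $\omega^{-1}(i)$, so its restriction to this set is a subquotient of $G_{n,i}$. It embeds into the product of its three restrictions, and Lemma \ref{lem:onecolour} applies.
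\end{proof}

\section{Cellular automata}\label{sec:ca}

The generators of $G$ act at the far end of a long run of $0$'s or of $2$'s. To make them local, we store the $2$'s to the right of a head and the other digits to its left, and we keep the end of each run of $0$'s in front of the run.

Let $X^\circ$ be the set of points with infinitely many digits equal to $2$ and infinitely many different from $2$. It is dense and $G$-invariant. The \emph{letters} of a point are the pairs $(d_i,\tau_{i+1})$, $i\geq0$; we speak of $0$-letters, $1$-letters and $2$-letters according to the digit. The sequence of letters of $x\in X^\circ$ factors uniquely as
$$
R_0\,L_1R_1\,L_2R_2\cdots,
$$
where each $R_i$ is a possibly empty word of $2$-letters, each $L_i$ has the digits $0^a1$ with $a\geq0$ or $0^a$ with $a\geq1$, and in the latter case $R_i$ is non-empty. Conversely, any such sequence with infinitely many non-empty $R_i$ arises in this way.

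The \emph{header} of $L_i$ consists of its $1$-letter (if any), followed by its last $0$-letter (if any). The other $0$-letters, in their original order, form the \emph{body}. Let $L_i^*$ be the header followed by the body. The \emph{summary} of a word of letters records whether it is empty, the parity of its length, and whether all its types are $0$. We decorate the letters as follows:
\begin{itemize}
\item each letter of $L_i^*$ carries the summary of the part of $L_i^*$ after it;
\item the first letter of $L_i^*$ is marked, and records whether $R_i$ is empty;
\item the last letter of each non-empty $R_i$ is marked.
\end{itemize}
The \emph{code} of $x$ is the following bi-infinite sequence, considered up to a shift. It has one \emph{head} symbol, which records $\tau_0$ and whether $R_0$ is empty. Going right from the head we read $R_0R_1\cdots$, and going left we read $L_1^*L_2^*\cdots$. The code determines $x$. Let $\Sigma$ be the finite set of symbols which occur in codes.

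\begin{lemma}\label{lem:local}
For $s\in\cS$, the code of $sx$ is obtained from the code of $x$ by rewriting the seven cells centred at the head, in a way that depends only on their content. The head moves by at most one cell.
\end{lemma}

\begin{proof}
As $\tau_0$ is stored in the head, we need not treat $\alpha'$ and $\beta'$ separately.

The map $\beta$ changes the first digit of $L_1$. If $L_1$ is a single letter and $R_1$ is non-empty, only one cell changes. If $L_1$ is a single letter and $R_1$ is empty, this $1$-letter turns into a $0$-letter and is prefixed to $L_2$. In the code, it is moved to just after the header of $L_2$. The body of $L_2$ keeps its decorations, so only three cells are involved. The remaining case, when $L_1$ has at least two letters, is the inverse of this one.

Now consider $\alpha$ and the gates. Let $d_j$ be the first non-zero digit. These maps change only $(\tau_j,d_j,\tau_{j+1})$, and the change depends only on this triple, on the parity of $j$, and on whether $\tau_0,\dots,\tau_{j-1}$ all vanish. If $R_0$ is non-empty then $j=0$, and otherwise $j$ is the number of $0$-letters in $L_1$. The letter $(d_j,\tau_{j+1})$ is next to the head: on the left if $d_j=1$, on the right if $d_j=2$. The type $\tau_j$ is in the head if $j=0$, and in the $0$-letter of the header of $L_1$ otherwise. In the latter case the remaining information is in the head and in the summary carried by that $0$-letter.

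A change of $\tau_j$ or $\tau_{j+1}$ affects no summary outside of the header. A change of $d_j$ from $1$ to $2$ moves its letter across the head, where it is marked exactly if $R_1$ was empty. If $j=0$, the head now records that $R_0$ is non-empty. If $j>0$, the $0$-letter of the header becomes marked and records that $R_1$ is non-empty. A change from $2$ to $1$ reverses this.
\end{proof}

\begin{proposition}\label{prop:ca}
There is a finitely generated group $\Gamma\leq\Aut(\Sigma^\Z)$ which maps onto $G$ with a locally finite kernel.
\end{proposition}

\begin{proof}
In a configuration from $\Sigma^\Z$, put a \emph{wall} between two adjacent cells if their symbols do not appear next to each other, in this order, in any code. The walls cut the configuration into finite or infinite \emph{segments}. Different symbols are used on the two sides of the head, so a segment has at most one head.

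\textbf{Claim.} A finite word with a head and without walls occurs in a code, and this code can be chosen so that its right half is not eventually periodic.

Indeed, read the word leftwards from the head. The first letter is marked. A letter with the empty summary is followed by a marked letter. Any other letter is followed by an unmarked $0$-letter, and its summary is computed correctly from the type and the summary of the latter. So after appending $0$-letters that realise the last summary, we have a sequence of correctly decorated words $L_i^*$. Continue it so that infinitely many $R_i$ are declared non-empty. On the right, any continuation with infinitely many marks will do. This proves the Claim.

For $s\in\cS$, define $\tilde s$ on each segment separately. Suppose that the segment has a head at position $i$ and contains $[i-4,i+4]$. Then Lemma \ref{lem:local} prescribes a rewriting, and a new position $i'$ of the head. We perform it if the segment also contains $[i'-4,i'+4]$. In all other cases, the segment is left alone. The word on the union of the two intervals occurs in a code both before and after the rewriting, and its end cells do not change. It follows that $\tilde s$ preserves the walls and that $\tilde s^2=1$. Being given by a local rule, $\tilde s$ belongs to $\Aut(\Sigma^\Z)$.

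Let $\Gamma=\langle\tilde s\mid s\in\cS\rangle$. It acts on codes as $G$ acts on the dense set $X^\circ$, so $\tilde s\mapsto s$ defines a homomorphism onto $G$. An element of the kernel takes each code to a shift of itself, while changing only a bounded neighbourhood of the head. For codes as in the Claim, that shift is trivial. Hence, given finitely many elements of the kernel, there is $l$ such that they change only cells within distance $l$ of a head, and fix every segment whose head is further than $l$ from its ends. The group that they generate therefore changes only cells within distance $2l$ of the ends of a segment. Its orbits on segments have bounded size, and so it is finite.
\end{proof}

\section{Frequencies}\label{sec:freq}

Let us explain what comes next. The map $t_j^3$ is a product of commuting maps, one for each value of $(\tau_j,d_j,\tau_{j+1})$. The map $p_j^3$ is a product of roughly $k^2$ of them, while $t_{j+1}$ and $p_{j+1}$ involve at most $k$. The gates shuffle these factors and invert some of them. So on an almost invariant vector, the frequencies at scale $j+1$ ought to be much smaller than those at scale $j$. In this section we prove the commutative part of this statement.

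Let $I=K\times D\times K$. We call $(\tau,d,\tau')\in I$ a \emph{side} index if $(\tau,d)\neq(0,0)$. A \emph{side function} is a bounded Borel function of $u\in\T^I$ which depends only on the side coordinates. Let $\pi:\T^I\to\T^I$ permute the coordinates by rotating $d$ modulo $3$, and write
$$
\Av h=\tfrac13(h+h\circ\pi+h\circ\pi^2).
$$
The group $\Sym(M)$ acts on $\T^I$ by permuting the quantities $v_e=(-1)^du_e$, where $e=(\tau,d,\tau')\in M$, and fixing the other coordinates.

Given parameters $0<\lambda,\delta\leq1/100$, define for $x\in\T$
$$
\psi(x)=\sqrt{|x|/\delta},\qquad f(x)=\min\{\lambda,\psi(x)\}.
$$
Both functions are even and subadditive, and $f(x)=\lambda$ exactly when $|x|\geq\varrho:=\lambda^2\delta$. For $Q\in\{K,P\}$, consider the sums
$$
z=\sum_{e\in I}u_e,\qquad
\sigma=\sum_{e\in P\times D\times K}u_e,\qquad
a_Q=\sum_{\tau'\in Q}u_{00\tau'}.
$$
The first two are $\pi$-invariant, and $\sigma$ involves only side coordinates. Finally, put
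$$
r=\min\Big\{\lambda,\sum_{e\text{ side}}\psi(u_e)\Big\},\qquad w=1-r/\lambda.
$$
These are $\Sym(M)$-invariant side functions.

\begin{proposition}\label{prop:classical}
There are constants $c,C_0>0$, depending only on $k$, such that for all $\lambda,\delta$ there are side functions $h_\rho$, $\rho\in\cR$, with $|h_\rho|\leq C_0r$, for which $\Delta=\sum_{\rho\in\cR}(h_\rho\circ\rho-h_\rho)$ satisfies
$$
\Av\Big(w\cdot\big(\tfrac{11}{10}\psi(a_K)+2f(a_P)\big)+cr+\Delta\Big)\leq\tfrac12\psi(z)+f(\sigma).
$$
\end{proposition}

Write $g\preceq g'$ if $\Av\big(g+\sum_{\rho\in\cR}(h_\rho\circ\rho-h_\rho)\big)\leq\Av g'$ for some side functions with $|h_\rho|\leq Cr$, where $C$ is independent of $\lambda$ and $\delta$. This relation is transitive, and respects sums and positive multiples. Since $\cR$ generates $\Sym(M)$, a telescoping sum shows that
\begin{equation}\label{eq:invariance}
h\preceq h\circ\gamma\preceq h
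\end{equation}
for $\gamma\in\Sym(M)$ and every side function with $|h|\leq Cr$.

\begin{lemma}\label{lem:all}
There is $c>0$, depending only on $k$, with $cr\preceq\frac12f(\sigma)$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of integer combinations $\ell$ of side coordinates such that $f(\ell)\preceq Cf(\sigma)$ for some $C$ independent of $\lambda,\delta$. It is a group containing $\sigma$, and it is $\Sym(M)$-invariant by \eqref{eq:invariance}. If $\ell\in\mathcal L$ and $\ell\circ\pi$ involves only side coordinates, then $\ell\circ\pi\in\mathcal L$.

Take $e,e'\in M$, with the first entry of $e$ in $P$ and that of $e'$ not in $P$. Their transposition changes $\sigma$ by $\pm(v_e-v_{e'})$. Hence all $v_e$ are congruent modulo $\mathcal L$, say to $v$. Thus $u_{\tau1\tau'}\equiv-v$ and $u_{\tau2\tau'}\equiv v$. For $\tau\neq0$, we can apply $\pi$ and $\pi^2$ to $u_{\tau1\tau'}+u_{\tau2\tau'}\in\mathcal L$, and find that $u_{\tau0\tau'}$ is congruent to both $v$ and $-v$. So $2v\equiv0$, and every side coordinate is congruent to $v$. As $\sigma$ is the sum of an odd number $3k|P|$ of them, we get $v\equiv0$. It remains to note that $r\leq\sum_{e\text{ side}}f(u_e)$.
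\end{proof}

The constant in the last lemma is poor. The next one is where the size of $k$ pays off. Put $y_{\tau\tau'}=u_{\tau1\tau'}+u_{\tau2\tau'}$, and define the side function
$$
Y_Q=\begin{cases}
f\big(\sum_{\tau'\in Q}y_{0\tau'}\big)&\text{if }\sum_{\tau\neq0,\,\tau'\in K}\psi(y_{\tau\tau'})<\lambda,\\
0&\text{otherwise.}
\end{cases}
$$

\begin{lemma}\label{lem:gain}
For $Q\in\{K,P\}$ we have $Y_Q\preceq96k^{-1/4}f(\sigma)$.
\end{lemma}

\begin{proof}
Consider the subgroup of $\Sym(M)$ generated by the permutations of the pairs $(\tau,\tau')$ and by the transpositions $(\tau,1,\tau')\leftrightarrow(\tau,2,\tau')$. It acts on the array $y$ by all signed permutations, and it fixes $\sigma-\sum_{P\times K}y_{\tau\tau'}$. Fix $u$, and apply a uniformly random element of this subgroup. Since $Y_Q\leq r$ and $f(\sigma)\leq r$, by \eqref{eq:invariance} it suffices to prove that $\E Y_Q\leq96k^{-1/4}\,\E f(\sigma)$.

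Represent the entries of $y$ by numbers in $[-\frac12,\frac12]$. Let $\nu$ be the Euclidean norm of $y$, which we may assume to be positive, and let $\bar f=\lambda\min\{1,\nu/\varrho\}^{1/2}$. We first show that
$$
\E Y_Q\leq2k^{-1/4}\bar f.
$$
The squared norm of the row $\tau=0$ has expectation $\nu^2/k$. Because of the random signs, this also bounds the second moment of $\sum_Qy_{0\tau'}$. Hence $\E Y_Q\leq\lambda(\nu/\varrho)^{1/2}k^{-1/4}$, which is enough if $\nu\leq2\varrho$. If $\nu>2\varrho$, observe that $Y_Q\neq0$ forces the other rows to have total squared norm less than $\varrho^2<\nu^2/4$. By Markov's inequality this has probability at most $4/(3k)$, which is again enough.

If all entries of $y$ have size at least $\varrho$, then $Y_Q$ is always $0$. Otherwise, we finish by showing that $\E f(\sigma)\geq\bar f/48$.

Suppose first that some entry has size at least $3\varrho$, and pick another one of size less than $\varrho$. With probability at least $4/9$, exactly one of the two lands in $P\times K$. On this event, exchanging them changes $\sigma$ by an element of size at least $2\varrho$, so the two values of $f(\sigma)$ add up to at least $\lambda$. Thus $\E f(\sigma)\geq2\lambda/9$.

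Suppose now that all entries have size less than $3\varrho$. Condition on the permutation, and let $\nu_1$ be the norm of the part of $y$ landing in $P\times K$. Choose a subset of this part with norm $\nu_2$ satisfying $\min\{\nu_1,\varrho\}\leq\nu_2\leq4\varrho$, and let $S\in\R$ be its randomly signed sum. Reversing the signs on this subset changes $\sigma$ by $2S$, so $2\,\E f(\sigma)\geq\E f(2S)$. As $\E S^4\leq3\nu_2^4$, the Paley--Zygmund inequality gives $|S|\geq\nu_2/2$ with probability at least $3/16$. By Chebyshev's inequality, $|S|>1/4$ has probability at most $256\varrho^2\leq1/16$. So with probability at least $1/8$, the distance from $2S$ to $\Z$ is at least $\nu_2$. The conditional expectation of $f(\sigma)$ is therefore at least
$$
\tfrac1{16}\lambda\min\{1,\nu_1/\varrho\}^{1/2}\geq\tfrac1{16}(\nu_1/\nu)^2\bar f.
$$
Finally, the expectation of $(\nu_1/\nu)^2$ is $|P|/k\geq1/3$.
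\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:classical}]
Consider a point $u$ with $w(u)>0$, so that $\sum_{e\text{ side}}\psi(u_e)<\lambda$. Then $\psi(a_K)\leq\psi(z)+\lambda$. If $\psi(a_K)>10\lambda$, it follows that $\psi(a_K)\leq\frac{10}9\psi(z)$. Moreover, in this case $w$ vanishes at $\pi u$ and $\pi^2u$, where the summands of $a_K(u)$ have become side coordinates. If instead $\psi(a_K)\leq10\lambda$, then $\psi(a_K)\leq10f(a_K)$. Since $\frac13\cdot\frac{11}{10}\cdot\frac{10}9<\frac12$, we obtain
\begin{equation}\label{eq:split}
\Av\Big(w\cdot\big(\tfrac{11}{10}\psi(a_K)+2f(a_P)\big)\Big)\leq\tfrac12\psi(z)+11\Av\big(wf(a_K)+wf(a_P)\big).
\end{equation}

Next we check that $wf(a_Q)\leq3\Av Y_Q$. Put $x_d=\sum_{\tau'\in Q}u_{0d\tau'}$, so that $a_Q=x_0$. If $w(u)>0$, the condition in the definition of $Y_Q$ holds at $u$, $\pi u$ and $\pi^2u$, and so
$$
3\Av Y_Q=f(x_0+x_1)+f(x_0+x_2)+f(x_1+x_2)\geq f(2x_0).
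$$
If $f(x_0+x_1)=\lambda$, the required inequality is clear. Otherwise $|x_0|\leq|x_0+x_1|+|x_1|<2\varrho$, and then $f(x_0)\leq f(2x_0)$.

Thus the last term of \eqref{eq:split} is at most $33\Av(Y_K+Y_P)$. Our choice of $k$ gives $66\cdot96k^{-1/4}\leq\frac12$, so Lemmas \ref{lem:all} and \ref{lem:gain} yield $33(Y_K+Y_P)+cr\preceq f(\sigma)$, as required.
\end{proof}

\section{Almost invariant vectors}\label{sec:vectors}

We now turn Proposition \ref{prop:classical} into an operator inequality and sum it over the scales. The function $w$ serves as a cut-off: it discards the part of a vector where the side frequencies have become large. Each part is discarded only once, which is why the errors coming from the gates do not accumulate.

Let $0<\lambda,\delta_0\leq1/100$ and $N\geq1$. Put $\delta_j=(10/11)^{2j}\delta_0$, and choose $n$ with $3^{n-N-1}>\delta_N^{-1/2}$. Give $\Omega^n$ the uniform probability measure, and let
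$$
\mathcal H=L^2\big(\Omega^n;\ell^2(\Homeo(X))\big),\qquad(g\eta)(\omega)=g\cdot\eta(g^{-1}\omega).
$$
This is a unitary representation of $\A_n$. For a gate $b$, let $E_b$ be the projection given by the indicator function of $\Omega^n_b$. The same formula represents, on $E_b\mathcal H$, the group generated by $b$ and by the elements of $\A_n$ which are trivial on $C_{n-1}$.

For $j<N$ and $e\in I$, let $V_{j,e}\in\A_n$ act as $t_j^3$ on the part of $C_j$ where $(\tau_j,d_j,\tau_{j+1})=e$, and trivially elsewhere. For a fixed $j$ these maps commute; denote their frequencies by $u\in\T^I$. Lemma \ref{lem:t} gives the following dictionary:
\begin{itemize}
\item conjugation by $t_j$ acts on functions of $u$ by $\pi^{\pm1}$;
\item $t_j^3$, $p_j^3$, $t_{j+1}$ and $p_{j+1}$ have frequencies $z$, $\sigma$, $a_K$ and $a_P$;
\item on $E_b\mathcal H$, conjugation by a gate $b$ acts on side functions by $\rho$ if $b$ has the factor $\rho_j$, and trivially if it has no factor at scale $j$.
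\end{itemize}
We use the subscript $j$ for the functions of Section \ref{sec:freq} with $\delta=\delta_j$, and for the resulting operators at scale $j$. Let $\chi_j$ be the indicator function of $\{|z|>\delta_j\}$, and put
$$
W_j=w_0\cdots w_{j-1},\qquad\Psi_j=\psi_j(t_j)+f_j(p_j^3),\qquad\Phi_j=(1+\Psi_j)^{-1},
$$
with $W_0=1$. For a side index $e$, the map $V_{j,e}$ is supported in $C_j\setminus C_{j+1}$. Hence side functions at scale $j$ commute with all $E_b$, and with all the operators from later scales. In particular $0\leq W_j\leq1$, and
\begin{equation}\label{eq:telescope}
W_jr_j=\lambda(W_j-W_{j+1}).
\end{equation}

Finally, fix $\xi\in\mathcal H$ with $\|\xi(\omega)\|=1$ for all $\omega$. Write $\langle B\rangle=\langle B\xi,\xi\rangle$, and
$$
\mathcal E_j=\sum_{b\text{ a gate}}\big\|(W_jr_j)^{1/2}(b-1)E_b\xi\big\|^2.
$$

Our first lemma says that it does little harm that a gate is available for only some of the colourings. The reason is that $t_j^3$ brings new colours to $C_{n-1}$ without changing the frequencies.

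\begin{lemma}\label{lem:decouple}
There is a constant $C_1$, depending only on $k$, such that for all $j<N$
$$
|\langle W_j\Delta_j\rangle|\leq\tfrac c4\langle W_jr_j\rangle+C_1\big(\langle W_jr_j\chi_j\rangle+\mathcal E_j+\sqrt{\delta_j}\big).
$$
\end{lemma}

\begin{proof}
Put $\eta=(W_jr_j)^{1/2}\xi$, so that $\|\eta\|\leq1$. Fix $\rho\in\cR$, let $b$ be the gate with the factor $\rho_j$, and write $E=E_b$. Let $h=h_\rho/r$ at scale $j$ (with $0/0=0$) and $B=h\circ\rho-h$. Then $\|h\|\leq C_0$, and the contribution of $\rho$ to $\langle W_j\Delta_j\rangle$ is $\langle B\eta,\eta\rangle$.

On $E\mathcal H$ we have $B=bhb-h$, and $b$ commutes with $W_jr_j$. Therefore
$$
|\langle BE\eta,\eta\rangle|\leq2C_0\|\eta\|\,\|(b-1)E\eta\|\leq2C_0\|\eta\|\,\mathcal E_j^{1/2}.
$$

Let $Z=t_j^3$, $m=\lceil\delta_j^{-1/2}\rceil$ and $\bar E=\frac1m\sum_{s=0}^{m-1}Z^{-s}EZ^s$. For $0\leq s<m$ we have $\|(Z^s-1)\eta\|\leq7\sqrt{\delta_j}+2\|\chi_j\eta\|$. Since $Z$ commutes with $B$, this gives
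$$
|\langle B(\bar E-E)\eta,\eta\rangle|\leq4C_0\|\eta\|\big(7\sqrt{\delta_j}+2\|\chi_j\eta\|\big).
$$

The map $Z$ acts on $C_{j+1}$ as $t$. By Lemma \ref{lem:t} and the choice of $n$, the $(n-1)$-cylinders $Z^{-s}C_{n-1}$, $0\leq s<m$, are distinct. So $\bar E$ is multiplication by the average of $m$ independent indicator functions, each of mean $q=3^{-3k}$. As $\|\xi(\omega)\|=1$ for all $\omega$, we get $\|(\bar E-q)\xi\|\leq m^{-1/2}\leq\delta_j^{1/4}$. The same bound holds for $\eta$, because $\bar E$ commutes with $W_jr_j$. Hence
$$
|\langle B(\bar E-q)\eta,\eta\rangle|\leq2C_0\|\eta\|\,\delta_j^{1/4}.
$$

Adding the three estimates and summing over $\rho$, we arrive at
$$
|\langle W_j\Delta_j\rangle|\leq30q^{-1}|\cR|C_0\,\|\eta\|\big(\|\chi_j\eta\|+\mathcal E_j^{1/2}+\delta_j^{1/4}\big).
$$
The lemma follows from the inequality $xy\leq\frac c4x^2+\frac1cy^2$.
\end{proof}

The second lemma removes the averaging over $\pi$.

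\begin{lemma}\label{lem:mean}
Let $A\geq\frac12$ be a bounded Borel function of the frequencies at scale $j$, such that $\Av A\leq\Theta:=1+\psi_j(z)/\sqrt3+f_j(\sigma)$. Then $\Phi_j\leq A^{-1}+\sqrt{6\delta_j}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $t_j$ for the frequencies in $(-\frac16,\frac16]$. It commutes with $\Phi_j$ and $\Theta$. On its range we have $\psi_j(t_j)=\psi_j(z)/\sqrt3$, and on the orthogonal complement $\psi_j(t_j)\geq(6\delta_j)^{-1/2}$. Thus $\Phi_j\leq\Pi\Theta^{-1}+\sqrt{6\delta_j}$.

Since $\pi^3=1$, we can write $A=\Av A+A_++A_-$ with $t_jA_\pm t_j^{-1}=\zeta^{\pm1}A_\pm$, where $\zeta$ is a primitive cube root of unity. The operators $A_\pm$ shift the frequency of $t_j$ by a third, so $\Pi A_\pm\Pi=0$, and hence $\Pi A\Pi\leq\Pi\Theta$. This says that $B=A^{1/2}\Pi\Theta^{-1/2}$ satisfies $B^*B\leq1$. Then also $BB^*\leq1$, that is, $\Pi\Theta^{-1}\leq A^{-1}$.
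\end{proof}

None of $c$, $C_0$, $C_1$ depends on $\lambda$. We put $C_2=c+2|\cR|C_0+C_1$, and from now on we fix $\lambda\leq1/100$ so small that $C_2\lambda\leq\frac1{20}$ and $8C_2^2\lambda\leq c$.

\begin{proposition}\label{prop:main}
Suppose that $\|s\xi(\omega)-\xi(s\omega)\|\leq\eps$ for all $s\in\cS$ and $\omega\in\Omega^n_s$. Then
$$
\tfrac12c\lambda\big(1-\langle W_N\rangle\big)\leq4\sqrt{\eps/\delta_0}+C_1|\cS|\eps^2+11(C_1+3)\sqrt{\delta_0}.
$$
\end{proposition}

\begin{proof}
Fix $j<N$. Since $\psi_{j+1}=\frac{11}{10}\psi_j$ and $\frac{11}{10}\sqrt3<2$, the operator $\Psi_{j+1}$ is a function of the frequencies at scale $j$ which is at most $\frac{11}{10}\psi_j(a_K)+2f_j(a_P)$. Put
$$
H=cr_j+\Delta_j+C_1r_j\chi_j,\qquad A=1+w_j\Psi_{j+1}+H.
$$
We have $|H|\leq C_2r_j$, so $H=(1-w_j)v$ for a function $v$ with $|v|\leq C_2\lambda\leq\frac1{20}$. Also $C_1r_j\chi_j\leq\frac1{20}\psi_j(z)$. As $\frac12+\frac1{20}<1/\sqrt3$, Proposition \ref{prop:classical} shows that Lemma \ref{lem:mean} applies to $A$.

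Now $A=w_j(1+\Psi_{j+1})+(1-w_j)(1+v)$. By the convexity of $x\mapsto1/x$ and the bound $(1+v)^{-1}\leq1-v+2v^2$,
$$
A^{-1}\leq w_j\Phi_{j+1}+(1-w_j)-H+2C_2^2\lambda r_j.
$$
The last term is at most $\frac c4r_j$. Rearranging the conclusion of Lemma \ref{lem:mean}, we get
$$
w_j(1-\Phi_{j+1})+\tfrac{3c}4r_j+\Delta_j+C_1r_j\chi_j\leq(1-\Phi_j)+3\sqrt{\delta_j}.
$$
Multiply by the positive contraction $W_j$, which commutes with all the terms, evaluate at $\xi$, and use Lemma \ref{lem:decouple}:
$$
\langle W_{j+1}(1-\Phi_{j+1})\rangle+\tfrac c2\langle W_jr_j\rangle\leq\langle W_j(1-\Phi_j)\rangle+C_1\mathcal E_j+(C_1+3)\sqrt{\delta_j}.
$$

We sum this over $j<N$, and drop the non-negative term $\langle W_N(1-\Phi_N)\rangle$. By \eqref{eq:telescope}, $\sum_jW_jr_j=\lambda(1-W_N)\leq1$, and in particular $\sum_j\mathcal E_j\leq|\cS|\eps^2$. Moreover $\sum_j\sqrt{\delta_j}\leq11\sqrt{\delta_0}$. Finally, $\|t\xi-\xi\|\leq2\eps$ and $\|p^3\xi-\xi\|\leq6\eps$, so Jensen's inequality gives
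$$
\langle1-\Phi_0\rangle\leq\langle\psi_0(t)\rangle+\langle\psi_0(p^3)\rangle\leq(\sqrt2+\sqrt6)\sqrt{\eps/\delta_0}\leq4\sqrt{\eps/\delta_0}.
$$
Together these prove the proposition.
\end{proof}

\begin{theorem}\label{thm:main}
Let $Y$ be an uncountable sofic shift, for instance a full shift on at least two letters. Then $\Aut(Y)$ has a finitely generated subgroup without Property A. In particular, $\Aut(Y)$ is not exact.
\end{theorem}

\begin{proof}
By (E1), it suffices to show that the group $\Gamma$ of Proposition \ref{prop:ca} does not have Property A. Suppose that it does. Choose first $\delta_0$ and then $\eps$ so small that the right-hand side in Proposition \ref{prop:main} is less than $c\lambda/4$. Let $F\subset G$ be the finite set provided by Proposition \ref{prop:criterion} for this $\eps$.

The sets $C_{j}\setminus C_{j+1}$ are pairwise disjoint, so we can choose $N\geq1$ such that no non-trivial element of $FF^{-1}$ is supported in $C_{N-1}\setminus C_N$. Choose $n$ as at the start of this section. By Propositions \ref{prop:criterion} and \ref{prop:monodromy}, there is a vector $\xi$ which satisfies the hypothesis of Proposition \ref{prop:main}, with every $\xi(\omega)$ a unit vector supported in $F$. We conclude that $\langle W_N\rangle>\frac12$.

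On the other hand, take a side index $e$ and let $V=V_{N-1,e}$. It has infinite order and is supported in $C_{N-1}\setminus C_N$. So for all integers $s\neq0$ we have $V^sF\cap F=\emptyset$, and hence $\langle V^s\rangle=0$. The spectral measure of $V$ at $\xi$ is thus the Lebesgue measure on $\T$. Since $w_{N-1}$ vanishes unless $|u_e|<\lambda^2\delta_{N-1}$, we obtain
$$
\langle W_N\rangle\leq\langle w_{N-1}\rangle\leq2\lambda^2\delta_{N-1}<\tfrac12,
$$
a contradiction.
\end{proof}

\begin{corollary}
The finitely generated, residually finite group $\PAut[2;3]$ does not have Property A.
\end{corollary}

\begin{proof}
By (E2), it contains a copy of $\Gamma$.
\end{proof}

\end{document}
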